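\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}
{\par\addvspace{0.3cm}\noindent{\rm Proof. }}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.25cm}}

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\iv}{^{-1}}
\newcommand{\iy}{\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pf}{\mathrm{Pf}}

\begin{document}

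\title{The asymptotics of the emptiness formation probability of the XXZ chain in the whole critical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the probability $P(m)$ of finding $m$ consecutive up spins in the ground state of the XXZ chain with anisotropy $\Delta=\cos\pi\nu$ satisfies
$$
\log P(m)=-\frac{m^2}{2\pi}\int_\R\log\frac{\nu\sinh 2x}{\sinh 2\nu x}\,\frac{dx}{\cosh x}
-\Big(\frac1{12}+\frac{\nu^2}{3(1-\nu)}\Big)\log m+\log A+o(1)
$$
with a constant $A>0$, for every $-1<\Delta\le1$. This is the conjecture of Korepin, Lukyanov, Nishiyama and Shiroishi, the analogue for interacting particles of the large gap asymptotics of the sine kernel determinant. The range $\Delta<0$ is reached by an interpolation argument and by a new exact formula, which expresses $P(m)$ as an average over a positive spectral measure of the Ruijsenaars system.
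\end{abstract}


\section{Introduction}

Let $P(m)$ be the probability that $m$ given consecutive spins all point up in the ground state of the infinite chain with the Hamiltonian
$$
\sum_j\big(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y+\Delta\,\sigma_j^z\sigma_{j+1}^z\big),
\qquad \Delta=\cos\pi\nu,\quad 0\le\nu<1.
$$
Korepin, Lukyanov, Nishiyama and Shiroishi \cite{KLNS} conjectured, with numerical support, that
\begin{equation}\label{f.main}
P(m)\sim A\,m^{-\gamma}\,\sC^{-m^2},\qquad m\to\iy,
\end{equation}
where $A$ is an unspecified positive constant and
\begin{equation}\label{f.const}
\gamma=\frac1{12}+\frac{\nu^2}{3(1-\nu)},\qquad
\sC=\frac{\Gamma(1/4)^2}{\pi\sqrt{2\pi}}
\exp\Big(-\int_0^\iy\frac{\sinh^2(\nu t)\,e^{-t}}{\cosh(2\nu t)\sinh t}\,\frac{dt}{t}\Big).
\end{equation}

For $\Delta=0$ the chain is a system of free fermions and $P(m)$ is the determinant of a discrete sine kernel. Then (\ref{f.main}) follows from Widom's theorem on Toeplitz determinants for an arc \cite{W,STN}. The continuous counterpart is Dyson's formula, whose proof was completed by Ehrhardt \cite{E} and Krasovsky \cite{Kr}. For $\Delta=1/2$ there is a product formula for $P(m)$, found by Razumov and Stroganov \cite{RS} and proved by Kitanine, Maillet, Slavnov and Terras \cite{KMST1}. For general $\Delta$ the latter authors \cite{KMST2} obtained the rate $\sC$ by a formal saddle point argument, and Crawford, Ng and Starr \cite{CNS} proved upper and lower bounds of the form $e^{-cm^2}$. Field theoretic and hydrodynamic approaches to emptiness formation can be found in \cite{AK,AKh}.

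In this paper we prove (\ref{f.main}) for all $0\le\nu<1$ (Theorem \ref{t.main}). We show that $A$ exists and is positive, but we do not evaluate it in closed form. Along the way we obtain, for $\nu>0$, the identity
\begin{equation}\label{f.spec0}
P(m)=\int\prod_{j=1}^m\frac1{2\cosh p_j}\;d\mathbb P_m(p),
\end{equation}
where $\mathbb P_m$ is an explicit probability measure on configurations symmetric about the origin.

The only fact about the spin chain that we use is the multiple integral representation of $P(m)$, on which \cite{KLNS} is based as well. It is due to Jimbo and Miwa \cite{JM} and to Kitanine, Maillet and Terras \cite{KMT}. For the justification of the thermodynamic limit see Kozlowski \cite{Koz}.


\section{Notation}

Throughout, $\nu$ is fixed, $\zeta=\pi\nu$ and $L=\log m$. The letters $C,c$ denote positive constants which do not depend on $m$ or on the cutoff parameters $\ell,n,\Lambda$ introduced below. We write $x_{jk}=x_j-x_k$. For $\nu>0$ put
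$$
s(v)=\sinh v,\quad S(v)=\sinh\frac v\nu,\quad K=\frac sS,\quad
\Omega(v)=\prod_{j<k}K(v_{jk}),\quad \kappa_0=\frac1\nu-1.
$$
Thus $K(0)=\nu$ and $K(v)\asymp e^{-\kappa_0|v|}$ on $\R$. We define
\begin{align}
P_\al(m)={}&\frac{1}{m!\,(2\zeta)^m\Omega(0)}\int_{\R^m}e^{\al\sum\la_j}\,\mathcal I(\la)
\prod_{j>k}\frac{S(\la_{jk})}{s(\la_{jk}+i\zeta)s(\la_{jk}-i\zeta)}\nonumber\\
&\qquad\times\prod_j\Big(\frac{s(\la_j+i\zeta/2)s(\la_j-i\zeta/2)}{\cosh(\la_j/\nu)}\Big)^m d\la,
\label{f.int}\\
\mathcal I(\la)={}&\lim_{\xi\to0}\frac1{\prod_{j>k}s(\xi_{jk})}
\det\Big(\frac1{s(\la_j-\xi_k+i\zeta/2)\,s(\la_j-\xi_k-i\zeta/2)}\Big)_{j,k=1}^m.\nonumber
\end{align}
The multiple integral representation, in the form \cite[(2.1)--(2.2)]{KMST2}, states that $P(m)=P_0(m)$. The value for $\nu=0$ is the limit as $\nu\to0$.

The function $\mathcal I(\la)\prod_j|s(\la_j+i\zeta/2)|^{2m}/\prod_{j>k}s(\la_{jk})$ is a Laurent polynomial of degree at most $m-1$ in each $e^{\pm\la_j}$. Hence the integrand for $\al=0$ is $O(e^{-\sum|\la_j|/\nu})$, and $P_\al(m)$ is analytic for $|\Re\al|<1/\nu$ and bounded in smaller strips. The substitution $\la\mapsto-\la$ shows that it is even in $\al$.

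\medskip
The map $x\mapsto\tanh(x/2)$ takes the strip $|\Im x|<\pi/2$ onto the unit disc. Accordingly we label the points $z=e^{i\theta}\ne\pm1$ of the unit circle $\T$ by pairs $(x,\eps)\in\R\times\{\pm1\}$, where
$$
\theta=2\eps\arctan e^{-x},\qquad |d\theta|=dx/\cosh x.
$$
Let $z_j=(x_j,\eps_j)$ be the eigenvalues of a Haar distributed unitary $m\times m$ matrix, with expectation $\E$. Their distribution is
\begin{equation}\label{f.cue}
\frac1{m!}\prod_{j<k}(2\cosh x_{jk}-2\eps_j\eps_k)\prod_j\frac{dx_j}{2\pi\cosh^m x_j}.
\end{equation}
We encode them in the centred pair $X=(X_1,X_2)$,
$$
X_1=\sum_j\eps_j\delta_{x_j},\qquad
X_2(x)=\#\{j:x_j>x\}-m\int_x^\iy\frac{du}{\pi\cosh u}.
$$
Pairs are multiplied componentwise, and $\langle F,X\rangle=\int(F_1X_1+F_2X_2)\,dx$. Functions of $\omega$ act as Fourier multipliers. Put
$$
\Gamma=(\Gamma_1,\Gamma_2)=\Big(\frac\omega\pi\coth\frac{\pi\omega}2,\ \frac1{\pi\omega}\tanh\frac{\pi\omega}2\Big),
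\qquad (y,y')=\langle\Gamma\iv y,y'\rangle,
$$
and let $\cH$ be the Hilbert space with the norm $(y,\bar y)^{1/2}$. With a real pair $y=\Gamma F$ we associate two functions on $\T$,
$$
f=\eps F_1(x)+\int_0^xF_2,\qquad g=\pi\eps y_2(x)-\pi\int_0^xy_1.
$$
Then $(y,X)=\sum_jf(z_j)-mf_0$, where $f_k$ are the Fourier coefficients of $f$. Solving the Dirichlet problem in the strip by Fourier transformation, one finds that $(y,y)=\sum_k|k||f_k|^2$ and that $g$ is conjugate to $f$. If $y$ or $F$ is smooth and compactly supported, then $f$ and $g$ are smooth on $\T$.

Let $P_+$ be the Riesz projection on $L^2(\T)$ and $H(u)=(I-P_+)uP_+$ the Hankel operator. For a Hilbert--Schmidt contraction $H$ put $\mathfrak d(H)=\det(I-H^*H)\in[0,1]$. The formula of Geronimo and Case \cite{GC} and Borodin and Okounkov \cite{BO} for Toeplitz determinants says that, for real smooth $f$,
\begin{equation}\label{f.BO}
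\E\,e^{(y,X)}=e^{(y,y)/2}D_m(y),\qquad D_m(y)=\mathfrak d\big(H(z^me^{ig})\big)\le1.
\end{equation}

\begin{lemma}\label{l.H}
For Hilbert--Schmidt contractions $|\mathfrak d(H)-\mathfrak d(H')|\le2\|H-H'\|_2$. For smooth $w$ and $N\ge1$,
$$
\|H(z^mw)\|_2^2\le m^{1-2N}\sum_{\eps}\int_\R\big|(\cosh x\;\partial_x)^Nw\big|^2\frac{dx}{2\pi\cosh x}.
$$
\end{lemma}
\begin{proof}
The contractions form a convex set. If $s_j$ are the singular values of $H$, the squared norm of the gradient of $\mathfrak d$ is $4\sum_js_j^2\prod_{k\ne j}(1-s_k^2)^2\le4$. The second claim follows from $\|H(z^mw)\|_2^2=\sum_{k\ge1}k|w_{-m-k}|^2$.
\end{proof}

A positive weight $w$ on $\R$ is called admissible if $w(x)\le Ce^{2|x-x'|/3}w(x')$. For a function $y$, possibly random, we write $y\prec w$ if every derivative of $y$ at $x$ is $O(w(x))$ in every $L^p$-norm ($p<\iy$) of the probability space. For kernels the notation refers to derivatives in both variables.

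Fix a smooth nonincreasing function $\chi_*$ which is $1$ on $(-\iy,0]$ and $0$ on $[1,\iy)$. For a large $R$ and $\ell\ge1$ put $\chi_\ell(x)=\chi_*((|x|-\ell)/R)$. By convention $\chi_0=0$.

\begin{lemma}\label{l.cut}
If $w$ is admissible and $y\prec w$, then $\Gamma^{\pm1}y\prec w$. The operators $\Gamma^{\mp1/2}\chi_\ell\Gamma^{\pm1/2}-\chi_\ell$ have norm $O(1/R)$ on $L^2$, uniformly in $\ell$.
\end{lemma}
\begin{proof}
The symbols $\Gamma_i^{\pm1}$ are analytic for $|\Im\omega|<1$ and grow at most linearly. Hence each of them is $(1-\partial^2)^2$ composed with a convolution whose kernel is $O(e^{-3|x|/4})$. This gives the first claim. Next, $|(\Gamma_i(\omega')/\Gamma_i(\omega))^{\pm1/2}-1|\le C|\omega-\omega'|$, and the Fourier transform of $\chi_\ell'$ has $L^1$-norm $O(1/R)$. Schur's test gives the second claim.
\end{proof}

We will use the two constants theorem in the following form, obtained by treating one variable at a time. Suppose a function is analytic and bounded by $B$ on a product of planar domains, and bounded by $\epsilon B$ on a product of real intervals inside it. Then it is bounded by $\epsilon^\delta B$ on each compact subset, where $\delta>0$ depends only on the sets.

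Finally, with $b=\pi\omega/(4\nu)$ let $T=(T_1,T_2)$ be given by
$$
T_1=\frac{\tanh(\nu b)\cosh((1-2\nu)b)}{\sinh b},\qquad
T_2=\frac{\sinh(|1-2\nu|b)}{\sinh b}.
$$
For $\nu=0$ we take the limits $T_1=e^{-\pi|\omega|/2}\tanh(\pi|\omega|/4)$ and $T_2=e^{-\pi|\omega|/2}$. These symbols are nonnegative and decay exponentially. Let $t^0=(1,1)$ if $\nu\ge1/2$ and $t^0=(1,-1)$ if $\nu<1/2$. Then
\begin{equation}\label{f.1-T}
1-t_1^0T_1=\frac{\sinh((1-\nu)b)\cosh2\nu b}{\sinh b\,\cosh\nu b},\qquad
1-t_2^0T_2=\frac{2\sinh((1-\nu)b)\cosh\nu b}{\sinh b},
\end{equation}
and both are bounded away from zero. For $t,h\in\C^2$ we define
\begin{equation}\label{f.Z}
Z_m(t,h)=\E\exp\Big(\tfrac12(X,tTX)+\langle h,X\rangle\Big).
\end{equation}


\section{Outline of the proof}

By expanding the determinant in (\ref{f.int}) and moving the contours we will obtain
\begin{equation}\label{f.id}
P_\al(m)=\sC^{-m^2}Z_m(t^0,h(\al)),\qquad
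h(\al)=\big(i\zeta(1+\al/2),\ 2\nu(1+\al)\big),
\end{equation}
for $|1+\Re\al|<\kappa_0$. The leading factor of (\ref{f.main}) is thereby split off exactly.

If the quadratic form in (\ref{f.Z}) is linearized by a Gaussian process, as with Korepin's dual fields \cite{Kor}, then $Z_m$ becomes an average of Toeplitz determinants whose symbols are singular at $\pm1$. The eigenvalues fill the region $|x|<L$, where $X$ is nearly Gaussian with covariance $\Gamma$. This suggests comparing $Z_m$ with a Gaussian integral $G(L)$ over that region, which behaves like a power of $m$ (Section \ref{s.G}).

For small real parameters, formula (\ref{f.BO}) shows that the region $|x|<L-n$ may be treated as exactly Gaussian, with an error smaller than any power of $e^{-n}$. The two ends which remain can then be separated and rescaled by M\"obius maps, as in \cite{E}. For the parameters that we need, the symbols are complex and we have only a rough bound $e^{Cn}$ (Section \ref{s.bound}). The two constants theorem combines these estimates and yields the convergence of $Z_m/G(L)$ (Section \ref{s.Z}).

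Two difficulties are left. First, if $\Delta\le0$, then $\al=0$ lies outside the strip in which (\ref{f.id}) holds, and the average (\ref{f.Z}) diverges there. We use (\ref{f.id}) on the line $\Re\al=-1$, reflect it to $\Re\al=1$, and interpolate. Second, the limit obtained in this way might be zero. We exclude this by the inequality $|P_{iu}(m)|\le P_0(m)$, $u\in\R$. The inequality is not visible in (\ref{f.int}), because $\mathcal I$ need not have a fixed sign for ordered $\la$. It comes from (\ref{f.spec0}), for which Section \ref{s.R} is the preparation. The proof is assembled in Section \ref{s.proof}.


\section{Auxiliary results}

\subsection{An expansion in Ruijsenaars functions}\label{s.R}

In this subsection $\nu>0$, and constants may depend on $m$. Put
$$
\hat K(p)=\frac1{2\cosh2p+2\cos\zeta},
$$
$$
M(v)=\prod_{j<k}\frac{S(v_{jk})^2}{|s(v_{jk}+i\zeta)|^2},\qquad
\hat M(p)=\prod_{j<k}s(p_{jk})^2|s(p_{jk}+i\zeta)|^2.
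$$
Define $\Phi_1(v,p)=e^{2ivp/\zeta}$ and, for $v=(v',v_m)$ and $p\in\R^m$,
\begin{equation}\label{f.rec}
\Phi_m(v,p)=\int_{\R^{m-1}}e^{2iv_m(\sum p_j-\sum q_k)/\zeta}\prod_{j,k}\hat K(p_j-q_k)\,\Phi_{m-1}(v',q)\hat M(q)\,dq.
\end{equation}
In particular $\Phi_m(0,p)>0$. These are the eigenfunctions of the hyperbolic Ruijsenaars system constructed by Halln\"as and Ruijsenaars \cite{HR}. The periods are $\zeta$ and $\pi$, and the coupling is $2\zeta$ in the variables $p$ and $\pi-\zeta$ in the variables $v$. For these values all double sine functions reduce to the elementary expressions above.

We use the difference equations of \cite{HR} and the theorems of Belousov, Derkachov, Kharchev and Khoroshkin \cite{BDKK} on bispectral duality and on the eigenvalues of the Baxter operators. In our notation they state that $\Phi_m$ is symmetric in $v$ and that, for real $v,p,w$ and $h_1\in\C$,
\begin{gather}
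\int_{\R^m}e^{2iw(\sum p_j-\sum q_k)/\zeta}\prod_{j,k}\hat K(p_j-q_k)\Phi_m(v,q)\hat M(q)\,dq
=c\prod_jK(v_j-w)\,\Phi_m(v,p),\label{f.R1}\\
\frac1{m!(2\zeta\sin\zeta)^m}\int_{\R^m}e^{2iw\sum v_j/\zeta}\prod_jK(v_j)^m\,\Phi_m(v,p)M(v)\,dv
=\prod_j\hat K(p_j+w)\,\Phi_m(0,p),\label{f.R2}\\
\sum_{\eps\in\{\pm1\}^m}e^{h_1\sum\eps_j}\prod_{\eps_j>\eps_k}\frac{s(i\zeta-v_{jk})}{s(v_{jk})}\,
\Phi_m\Big(v+\frac{i\zeta\eps}2,p\Big)=\prod_j2\cosh(p_j-h_1)\,\Phi_m(v,p).\label{f.R3}
\end{gather}

\begin{lemma}\label{l.Phi}
The iterated integral (\ref{f.rec}) converges absolutely if all $|\Im v_{jk}|<2\zeta$. For every $\epsilon>0$,
$$
|\Phi_m(v,p)|\le C_\epsilon\,\Phi_m(i\,\Im v,p)\exp\Big(-(\kappa_0-\epsilon)\sum_{j<k}|\Re v_{jk}|\Big).
$$
\end{lemma}
\begin{proof}
The variables form a triangular array with $l$ entries in row $l$, the row $m$ being $p$. Let $n_l(x)$ be the number of entries exceeding $x$ in row $l$, minus that number in row $l-1$. Write each distance between two entries as an integral over the points $x$ separating them. One finds, for fixed $p$, that the product of all factors $\hat K$ and $\hat M$ is $O(\exp(-2\sum_l\int n_l(n_l-1)\,dx))$.

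For $x>\max|p_j|$ we have $\sum_ln_l=0$. The exponential factors therefore contribute to the exponent at most $(2/\zeta)\max|\Im v_{jk}|\sum_l(n_l)_-$ per unit length, whereas $2n_l(n_l-1)\ge4(n_l)_-$. Moreover $\sum_l(n_l)_-\ge1$ as long as some entry exceeds $x$. The same holds on the left, and convergence follows.

By symmetry we may assume that $\Re v_1\ge\dots\ge\Re v_m$. Move row $l$ to the line $\R+i(m-l)\theta$, where $0<\theta<(\pi-\zeta)/2$. This does not change $\hat M$, it multiplies $|\hat K|$ by a bounded factor, and it produces the factor $\exp(-(2\theta/\zeta)\sum_{j<k}\Re v_{jk})$. Since $(\pi-\zeta)/\zeta=\kappa_0$, the bound follows.
\end{proof}

Let $n=\lfloor m/2\rfloor$. We consider the vectors $p=(p_1,-p_1,\dots,p_n,-p_n)$ with $p_j>0$, to which an entry $0$ is appended if $m$ is odd. Put $\xi_j^\pm=\cosh(2p_j\pm i\zeta)$ and $\xi_0=\cos\zeta$. Let $\mathcal V$ be the Vandermonde determinant of $\xi_1^+,\xi_1^-,\dots,\xi_n^+,\xi_n^-$, with $\xi_0$ appended if $m$ is odd. The phase of $\mathcal V$ is constant, because $\xi_j^\pm$ are complex conjugates and $\Im\xi_j^+>0$. Define the positive measure
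$$
d\varpi_m(p)=|\mathcal V|\prod_{j=1}^n\coth(p_j/\nu)\,dp_j.
$$
The next identity is of Littlewood type. Discrete identities supported on such symmetric configurations occur in the work of Rains and Vazirani \cite{RV}.

\begin{proposition}\label{p.Lit}
There is a constant $c_m>0$ such that
$$
\Omega(v)=c_m\int\Phi_m(v,p)\,d\varpi_m(p),\qquad v\in\R^m,
$$
and the integral converges absolutely.
\end{proposition}
\begin{proof}
The case $m=1$ is trivial. For $q\in\R^{m-1}$ and $l\in\{m-1,m\}$ put
$$
I_l(q)=\int\prod_{j\le l}\prod_{k\le m-1}\hat K(p_j-q_k)\,d\varpi_l(p),
$$
where $j$ runs over all $l$ entries of $p$. We claim that $I_m/I_{m-1}$ is independent of $q$. Since the entries of $p$ sum to zero, the claim together with (\ref{f.rec}) and (\ref{f.R1}) gives
$$
\int\Phi_m(v,p)\,d\varpi_m=c\prod_{j<m}K(v_j-v_m)\int\Phi_{m-1}(v',p)\,d\varpi_{m-1},
$$
and the proposition follows by induction. For $v=0$ all integrands are positive, and this case justifies Fubini's theorem for real $v$.

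To prove the claim, put $\Theta(\xi)=\prod_k(\xi+\cosh2q_k)\iv$. Up to constants, a pair $\pm p_j$ contributes the factor $\Theta(\xi_j^+)\Theta(\xi_j^-)$ to $I_l$, and an entry $0$ contributes $\Theta(\xi_0)$. On the space of functions $\Theta\cdot(\mbox{polynomial of degree}\le m-1)$, which contains the constant $1$, consider the skew form
$$
B(f,g)=\frac1i\int_0^\iy\coth(p/\nu)\big(f(\xi^+)g(\xi^-)-f(\xi^-)g(\xi^+)\big)\,dp.
$$
Let $g(\iy)=0$ and integrate $\tanh(p/\nu)\,g(\cosh2p)$ around the strip $|\Im p|\le\zeta/2$. The only poles are $\pm i\zeta/2$, on the boundary, and their half residues give
\begin{equation}\label{f.B1}
B(1,g)=\zeta\,g(\xi_0).
\end{equation}
Put $f_k=(\xi-\xi_0)\xi^k\Theta$ and $\mathbf f=(f_0,\dots,f_{m-3})$. By (\ref{f.B1}) the function $1$ is $B$-orthogonal to $\mathbf f$. By de Bruijn's formula \cite{dB}, each $I_l$ is expressed through the Pfaffian of $B$ on a list of functions, and unitriangular changes of the list do not alter this Pfaffian.

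If $m$ is even, we obtain
$$
I_m\propto\Pf(\Theta,\mathbf f,1)\propto\Theta(\xi_0)\Pf(\mathbf f)\propto I_{m-1}.
$$
If $m$ is odd, then $I_m\propto\Theta(\xi_0)\Pf(\mathbf f,f_{m-2})$. Here $f_{m-2}$ may be replaced by $1-\Theta/\Theta(\xi_0)$, which also vanishes at $\xi_0$ and equals $1$ at infinity. Hence $I_m\propto\Pf(\Theta,\mathbf f)\propto I_{m-1}$.
\end{proof}


\subsection{Gaussian integrals}\label{s.G}

Now let $0\le\nu<1$. By (\ref{f.1-T}) we can fix $t_i^*>\max(0,t_i^0)$ such that
$$
\theta_*=\max_{i,\omega}t_i^*T_i(\omega)<1.
$$
Put $\kappa=2\theta_*/(1+\theta_*)<1$ and $\delta_0=(1-\kappa)/16$. Let $Q$ be any convex combination of
$$
Q_\ell=\Gamma\iv-(1-\chi_\ell)\Gamma\iv(1-\chi_\ell)\qquad\mbox{and}\qquad Q'_\ell=\chi_\ell\Gamma\iv\chi_\ell.
$$
The operator $B=T^{1/2}\Gamma QT^{1/2}$ is selfadjoint and of trace class on $\cH$. By Lemma \ref{l.cut}, the spectrum of its $i$th component lies within $O(1/R)$ of $[0,\max T_i]$.

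We fix $R$ large, in particular so that $\|1-\chi_\ell\|^2\le2$ on $\cH$. We then choose thin open rectangles around the real segments from $0$ to $t_i^0$ such that, for $t_i$ in them and $b$ in the corresponding spectrum,
\begin{equation}\label{f.thin}
\Re(1-t_ib)\ge c,\qquad \Re\frac{t_i}{1-t_ib}\le\frac{t_i^*}{1-t_i^*b}.
\end{equation}
This is possible because $t/(1-tb)$ is strictly increasing in real $t$. Let $\cD$ be the set of all $(t,h)$ with $t_1,t_2$ in these rectangles, $h_1\in\C$ and $|\Re h_2|<\delta_0$. All estimates below are uniform on compact subsets of $\cD$.

With $\cC=tT\Gamma$ and the constant function $\eta=\Gamma(0)h$, define
$$
\cC_Q=(I-\cC Q)\iv\cC,\qquad \mu_Q=\eta+\cC_QQ\eta,\qquad
G_Q=\det(I-tB)^{-1/2}e^{\langle Q\eta,\mu_Q\rangle/2}.
$$
These are analytic on $\cD$, and so is $\log G_Q$. For $t\ge0$ and real $h$, let $y$ be the smooth stationary Gaussian process with mean $\eta$ and covariance $\cC$, independent of $X$. We write $\EE$ for the joint expectation. Then $G_Q=\EE\,e^{\langle y,Qy\rangle/2}$, and the law weighted by this exponential is Gaussian with mean $\mu_Q$ and covariance $\cC_Q$.

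We abbreviate $G(\ell)=G_{Q_\ell}$ and $G'(\ell)=G_{Q'_\ell}$. Let $\rho(x)=e^{-c|x|}$ with a sufficiently small $c$ if $\nu>0$, and $\rho(x)=(1+|x|)^{-5/4}$ if $\nu=0$. Put $r(x)=\int_x^\iy\rho$ and
\begin{equation}\label{f.beta}
\beta(t,h)=\sum_{i=1}^2\Big(\frac{\Gamma_i(0)h_i^2}{1-t_iT_i(0)}-\frac1{2\pi}\int_\R\log(1-t_iT_i)\,d\omega\Big).
\end{equation}

\begin{proposition}\label{p.G}
The following is true.
\begin{itemize}
\item[(i)] $\cC_Q(x,x')\prec\rho(x-x')$ and $\mu_Q(x)-\eta\prec|h|\,r(|x|-\ell)$.
\item[(ii)] As $\ell\to\iy$, the functions $\mu_Q(x\pm\ell)$ and $\cC_Q(x\pm\ell,x'\pm\ell)$ and all their derivatives converge with an error $O(r(\ell))$, uniformly for $|x|,|x'|\le\ell$.
\item[(iii)] $\partial_\ell\log G(\ell)$ is bounded. For $\Lambda\ge0$, the difference $\log G'(\ell+\Lambda)-\log G(\ell)$ is $O(1+\Lambda)$ and converges with an error $O((1+\Lambda)r(\ell))$.
\item[(iv)] $\log G(\ell)=\beta\ell+o(\ell)$. If $\nu>0$ or $h=0$, then $\log G(\ell)-\beta\ell$ converges with an error $O(r(\ell))$.
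\end{itemize}
\end{proposition}
\begin{proof}
By (\ref{f.thin}) and the rapid decay of $T$, the inverses
$$
(I-\cC Q)\iv=I+tT^{1/2}(I-tB)\iv T^{1/2}\Gamma Q
$$
are uniformly bounded on $L^2$. The kernels of $\cC$ and $\cC Q$ are $\prec e^{-c_0|x-x'|}$ for some $c_0>0$ if $\nu>0$, and $\prec(1+|x-x'|)^{-2}$ if $\nu=0$.

We use the Combes--Thomas argument with the weight $w(x)=e^{\epsilon|x-x'|}$, respectively $w(x)=(1+\epsilon|x-x'|)^{5/4}$. Conjugation by $w$ changes $\cC Q$ by an operator whose norm tends to zero with $\epsilon$. In the first case this follows from Schur's test. In the second case
$$
\Big|\frac{w(u)}{w(u')}-1\Big|\le C\min(1,\epsilon|u-u'|)+C\,\frac{(\epsilon|u-u'|)^{5/4}}{w(u')}\,1_{\epsilon|u-u'|>1}.
$$
Schur's test applies to the first term, and the second gives a Hilbert--Schmidt norm $O(\epsilon)$. Hence for a small fixed $\epsilon$ the functions $w\,\partial_{x'}^k\cC_Q(\cdot,x')$ are bounded in $L^2$. The equation $\cC_Q=\cC+\cC Q\cC_Q$ and the Cauchy--Schwarz inequality now give the first bound in (i), and the second follows from it.

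Next let the two endpoints of the cutoff vary independently. If a dot denotes the derivative with respect to an endpoint or to the coefficient of the convex combination, then
\begin{equation}\label{f.dot}
\dot\cC_Q=\cC_Q\dot Q\cC_Q,\qquad\dot\mu_Q=\cC_Q\dot Q\mu_Q,\qquad
2(\log G_Q)^{\textstyle\cdot}=\mathrm{tr}(\cC_Q\dot Q)+\langle\mu_Q,\dot Q\mu_Q\rangle.
\end{equation}
For an endpoint $x_0$, the form $\langle u,\dot Qu'\rangle$ is controlled by finitely many derivatives of $u$ and $u'$ with the weight $e^{-|x-x_0|/4}$. Its dependence on the other endpoint is exponentially small in $\ell$. The operator $Q'_\ell-Q_\ell=-\chi_\ell\Gamma\iv(1-\chi_\ell)-(1-\chi_\ell)\Gamma\iv\chi_\ell$ is a sum of two such terms.

By translation invariance, increasing $\ell$ amounts to keeping one endpoint fixed and moving the other one away. By (i) and (\ref{f.dot}), the $\ell$-derivatives of the functions in (ii) are therefore $O(|h|\rho(\ell))$ and $O(\rho(\ell)^2)$, respectively. This proves (ii). It also shows that the last expression in (\ref{f.dot}) is bounded and converges with an error $O(r(\ell))$, and with an error $O(\int_\ell^\iy\rho^2)$ if $h=0$. Integration gives (iii), and (iv) with some analytic function $\beta$.

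To identify $\beta$, let $t$ be small and write
$$
2\log G_Q=\sum_{k\ge1}\frac1k\,\mathrm{tr}(\cC Q)^k+\sum_{k\ge0}\langle Q\eta,(\cC Q)^k\eta\rangle.
$$
Away from $\pm\ell$, the kernel of $\cC Q$ approaches that of $tT$ inside the interval and zero outside. Dividing by $2\ell$ and passing to the limit term by term, we obtain (\ref{f.beta}). By analyticity it holds on $\cD$.
\end{proof}


\subsection{A bound for Toeplitz determinants with random symbols}\label{s.bound}

The inequality in (\ref{f.BO}) is of no use for $|x|>L$, where there are almost no eigenvalues. We treat the eigenvalues in this region separately. Let $\mathcal N$ be their number.

\begin{proposition}\label{p.bound}
For $k\ge1$ the probability of $\mathcal N=k$ is at most $C^{k^2}k^{-k^2/2}$. Moreover, let $n\ge1$ and let $y=\Gamma F$ be a real Gaussian process independent of $X$. Assume that
\begin{itemize}
\item[(a)] its covariance is at most $\kappa\Gamma$;
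\item[(b)] $y\prec w$ for an admissible $w\le1$ with $\int_{-L}^Lw^2\le Cn$;
\item[(c)] $|\EE F_2(x)|\le2\delta_0$ for $|x|\ge L+C$.
\end{itemize}
Then $\EE\,e^{(y,X)}\le e^{Cn}$.
\end{proposition}
\begin{proof}
Within this proof we may enlarge $R$. Let $f$ and $\tilde f$ be the functions associated with $F$ and $\chi_LF$. We add the same constant to both so that $\tilde f_0=0$. They agree for $|x|\le L$. We extend $\tilde f$ harmonically to the disc and write $\|\tilde f\|^2=\sum|k||\tilde f_k|^2$.

Fix the $k$ eigenvalues $z_1,\dots,z_k$ with $d_j=|x_j|-L>0$. Let $q=e^{-b/m}$, where $1\le b\le\max(k,1)$. Since $|z-z_j|^2\le q\iv|1-qz\bar z_j|^2$ on $\T$, we can estimate the integral over the other eigenvalues by (\ref{f.BO}), applied to $\tilde f+\sum_j\log|1-qz\bar z_j|^2$. This gives
$$
\E\big[e^{(y,X)}1_{\mathcal N=k}\big]\le q^{-km}\int e^{\|\tilde f\|^2/2+Y}\,
\frac{\prod_{j<l}|z_j-z_l|^2}{\prod_{j,l}|1-q^2z_j\bar z_l|}\prod_j\frac{d\theta_j}{2\pi},
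$$
where $Y=\sum_j(f(z_j)-\tilde f(qz_j))-mf_0$.

Let $\cS=\sum\min(d_j,d_l)$, the sum being over the ordered pairs $(j,l)$ with $x_jx_l>0$. There are at least $k^2/2$ such pairs, and $\cS\ge\sum d_j$. For these pairs $|z_j-z_l|\le4e^{-\min(d_j,d_l)}/m$, while $1-q^2\ge cb/m$. Each of the remaining pairs contributes a bounded factor. Hence
\begin{equation}\label{f.k}
\E\big[e^{(y,X)}1_{\mathcal N=k}\big]\le C^{k^2}b^{-k^2/2}\sum_\eps\int_{d_j>0}e^{\|\tilde f\|^2/2+Y-\cS}\,dx.
\end{equation}
Taking $y=0$ and $b=k$ proves the first assertion.

Now let $b=1$. In the strip, the point $qz_j$ has real part $\pm L+O(1)$, and its harmonic measure decays exponentially away from there. Since $F\prec1$, we get $Y=\int uF_2+O(k+1)$. Here $u$ is the signed sum of the indicator functions of the intervals between $\pm L$ and $x_j$, and the error term is a Gaussian variable measured in $L^2$. Note that $\int u^2=\cS$ and $\int|u|\le\cS$.

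With an error of the same size we may replace $F$ by $V=(1-\chi_{L+R})F$, and $u$ by its mollification $\tilde u$ at unit scale. Since $\Gamma_2\iv\le2+C\omega^2$,
$$
\int\tilde u\,\Gamma_2\iv\tilde u\le2\cS+Ck^2,\qquad
\Big|\EE\int\tilde uV_2\Big|\le2\delta_0\cS+Ck.
$$
Put $U=\chi_LF$ and use the norm $\langle F,\Gamma F\rangle^{1/2}$. Then $\|U\|=\|\tilde f\|$ and $\EE\|U\|^2\le Cn$. By (a) and Lemma \ref{l.cut}, the covariance of the pair $(U,V)$ is at most $\kappa'=\kappa+O(1/R)$. If we centre this pair and weight its law by $e^{\|U\|^2/2}$, the total mass is at most $e^{Cn}$. The new covariance is at most $(1/\kappa'-\Pi)\iv$, where $\Pi$ projects onto the first summand, so on the second summand it is still at most $\kappa'$.

These statements survive multiplication of the pair by a constant close to $1$. We can therefore split off the means and the error term by H\"older's inequality. For some $p>1$ and large $R$, this gives for the process $py$ in place of $y$
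$$
\EE\,e^{\|\tilde f\|^2/2+Y}\le\exp\Big(Cn+C(k+1)^2+\Big(\frac{1+\kappa}2+4\delta_0\Big)\cS\Big).
$$
The coefficient of $\cS$ is less than $1$. Hence (\ref{f.k}) yields $\EE[e^{p(y,X)}1_{\mathcal N=k}]\le e^{Cn}C^{k^2}$. By H\"older's inequality and the first assertion, $\EE[e^{(y,X)}1_{\mathcal N=k}]\le e^{Cn}C^{k^2}k^{-ck^2}$, which is summable in $k$.
\end{proof}


\subsection{Asymptotics of the unitary average}\label{s.Z}

Let $m$ be large. Fix a smooth real function $\sigma_0$ supported in $[-1/2,1/2]$ with $\pi\int\sigma_0=1$, and put $\sigma=(L\iv\sigma_0(x/L),0)$. Adding $\vt\sigma$ to $y$ changes the relative phase of $e^{ig}$ at the points $\pm1$ by $\vt$.

Let $n$ run through the list $1,2,\dots,\lfloor L/2\rfloor,L$, and let $n'$ be the successor of $n$ in it. With $\chi=\chi_{L-n}$, $Q=Q_{L-n}$ and $\Xi=(1-\chi)\Gamma\iv(X-\vt\sigma)$, define
\begin{equation}\label{f.Zn}
Z_{m,n}(\vt)=G(L-n)\,\E\exp\Big(\tfrac12\langle\Xi,\cC_Q\Xi\rangle+\langle\mu_Q,\Xi\rangle+\vt(\sigma,X)-\tfrac12\vt^2(\sigma,\sigma)\Big).
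\end{equation}
Let $\bar Z_{m,n}$ be its mean over $\vt\in[-\pi,\pi]$. For $n=L$ we have $\chi=0$ and $G(0)=1$, so that $Z_{m,L}(0)=Z_m(t,h)$. For $t\ge0$ and real $h,\vt$, Gaussian integration shows that
\begin{equation}\label{f.Zn2}
Z_{m,n}(\vt)=\EE\exp\Big((y-\phi,X)+(y,\phi)-\tfrac12(\phi,\phi)\Big),\qquad\phi=\chi y-\vt\sigma.
\end{equation}

\begin{lemma}\label{l.rough}
For $(t,h)\in\cD$ and $|\vt|<4n$, the function $Z_{m,n}(\vt)$ is analytic and $|Z_{m,n}(\vt)|\le e^{Cn}|G(L)|$. If $t,h,\vt$ are real, then also $Z_{m,n}(\vt)\ge e^{-Cn}G(L)$.
\end{lemma}
\begin{proof}
We have $G(L-n)/G(L)=e^{O(n)}$. Let $\Xi_0$ be the value of $\Xi$ at $\vt=0$. The exponent in (\ref{f.Zn}) equals $\frac12\langle\Xi_0,\cC_Q\Xi_0\rangle+(\psi,X)$ plus a constant of size $O(n)$, where
$$
\psi=(1-\chi)\big(\mu_Q-\vt\,\cC_Q(1-\chi)\Gamma\iv\sigma\big)+\vt\sigma.
$$
Let $\cC^*$ be the value of $\cC_Q$ at $t=t^*$. By (\ref{f.thin}), $\Re\cC_Q\le\cC^*$. Hence the expectation of the absolute value is at most $e^{Cn}\EE e^{(y^*,X)}$, where $y^*$ is Gaussian with mean $\Re\psi$ and covariance $(1-\chi)\cC^*(1-\chi)$.

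Let $J$ be multiplication by $1-\chi$ on $\cH$. The covariance operator of $y^*$ on $\cH$ is at most $J(\theta_*\iv-1+J^*J)\iv J^*\le\kappa$. This is condition (a) of Proposition \ref{p.bound}. Conditions (b) and (c) follow from Proposition \ref{p.G}(i), with $w=\max(n/L,\min(1,e^{(|x|-L+n)/2}))$. This proves the upper bound, and analyticity follows from it.

For real parameters we use Jensen's inequality, $\E X=0$ and $\cC_Q\ge-C\cC^*$. Note that $\frac12\E\langle\Xi_0,\cC^*\Xi_0\rangle\le\log\E e^{\langle\Xi_0,\cC^*\Xi_0\rangle/2}\le Cn$ by the argument just given.
\end{proof}

\begin{proposition}\label{p.real}
There are $\epsilon_0,\delta>0$ such that the following holds for every $N$, uniformly for $0<t_i<\epsilon_0$ and $-\epsilon_0<h_i<\epsilon_0$.
\begin{itemize}
\item[(i)] $|\bar Z_{m,n}-\bar Z_{m,n'}|\le C_Ne^{-Nn}G(L)$.
\item[(ii)] $|Z_{m,L}(\vt+2\pi)-Z_{m,L}(\vt)|\le C_Nm^{-N}$ for $-L\le\vt\le L$.
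\item[(iii)] $\bar Z_{m,L}/G(L)$ converges as $m\to\iy$, with an error $O(r(L)^\delta)$.
\end{itemize}
\end{proposition}
\begin{proof}
We first truncate. For $\Lambda$ larger than a suitable constant put $y^\Lambda=\chi_{L+\Lambda}y$. Define $Z^\Lambda_{m,n}(\vt)$ by (\ref{f.Zn2}) with $y^\Lambda$ in place of $y$, which does not change $\phi$. By (\ref{f.BO}),
\begin{equation}\label{f.ZL}
Z^\Lambda_{m,n}(\vt)=\EE\big[e^{(y^\Lambda,y^\Lambda)/2}D_m(y^\Lambda-\phi)\big]=G'(L+\Lambda)\,\EE'D_m(y^\Lambda-\phi),
\end{equation}
where $\EE'$ refers to the law weighted by means of $Q'_{L+\Lambda}$. We claim that
\begin{equation}\label{f.trunc}
|Z_{m,n}(\vt)-Z^\Lambda_{m,n}(\vt)|\le e^{Cn-\Lambda/2}G(L),\qquad -4n<\vt<4n.
\end{equation}

To see this, pass to the law weighted by means of $Q_{L-n}$. Then $y\prec1$, its mean is $\prec\epsilon_0$, and its covariance is at most $C\epsilon_0\Gamma$. The two integrands become $e^{A_1}$ and $e^{A_1-A_2}$, where
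$$
A_1=((1-\chi)y,X-\vt\sigma)+\vt(\sigma,X)-\tfrac12\vt^2(\sigma,\sigma),\qquad
A_2=(y-y^\Lambda,X+\phi).
$$
The variance of $\sum f(z_j)$ is at most $m\int f^2d\theta/2\pi$. Since $\Gamma\iv(y-y^\Lambda)\prec\min(1,e^{2(|x|-L-\Lambda)/3})$, we get $\|A_2\|_2\le Ce^{-\Lambda/2}$.

For small $\epsilon_0$, the fourth moments of $e^{A_1}$ and $e^{-A_2}$ are at most $e^{Cn}$. Indeed, Proposition \ref{p.bound} applies to eight times the terms containing $X$. The rest of $A_1$ is Gaussian with mean and variance $O(n)$, and the rest of $A_2$ is a Gaussian polynomial of degree two with small $L^2$-norm. Now (\ref{f.trunc}) follows from $|e^{A_1}-e^{A_1-A_2}|\le|A_2|e^{A_1}(1+e^{-A_2})$.

(i): Let $\phi$ and $\phi'$ belong to $(n,\vt)$ and $(n',\vt')$. Given $y$ and $\vt$, choose $\vt'\in[-\pi,\pi)$ such that $\pi\int(\phi_1-\phi_1')$ is a multiple of $2\pi$. The map $\vt\mapsto\vt'$ preserves the measure on $[-\pi,\pi)$. Up to a constant phase, the functions $e^{ig}$ associated with $y^\Lambda-\phi$ and $y^\Lambda-\phi'$ then coincide for $|x|\ge L-n+R$. Their difference is $\prec1$ under $\EE'$. By Lemma \ref{l.H},
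$$
\EE'|D_m(y^\Lambda-\phi)-D_m(y^\Lambda-\phi')|\le C_{N'}e^{-N'n}
$$
for every $N'$. Together with (\ref{f.ZL}), (\ref{f.trunc}) and Proposition \ref{p.G}(iii) this gives
$$
|\bar Z_{m,n}-\bar Z_{m,n'}|\le\big(e^{Cn-\Lambda/2}+C_{N'}e^{C\Lambda-N'n}\big)G(L).
$$
Take $\Lambda$ to be a large multiple of $n$, and then $N'$ large.

(ii): The argument is the same. The two functions $e^{ig}$ now coincide for $|x|\ge L/2$.

(iii): Assume $n+\Lambda+R\le L/2$. The function $y^\Lambda-\chi y$ is the sum of two pieces supported near $L$ and $-L$. Let $g_\pm$ be the associated functions, let $g_\sigma$ be the one associated with $\sigma$, and put $\varphi_\pm=z^m(e^{ig_\pm}-1)$. The symbol which defines $D_m(y^\Lambda-\phi)$ is
$$
z^me^{i\vt g_\sigma}+c_+\varphi_++c_-\varphi_-,\qquad|c_\pm|=1.
$$
By Lemma \ref{l.H}, the first term gives a Hankel operator of Hilbert--Schmidt norm $O(1/m)$. The operators $H_\pm=H(\varphi_\pm)=H(z^me^{ig_\pm})$ are contractions.

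The functions $\varphi_\pm$ are bounded by $2$ and supported on arcs of length $O(e^n/m)$ around $\pm1$. Let $E_\pm$ be multiplication by the indicator of the half circle centred at $\pm1$. Since the kernel of $P_+$ is bounded away from the diagonal, $\|H_\pm-E_\pm H_\pm E_\pm\|_2^2\le Ce^n/m$. Lemma \ref{l.H} therefore gives, uniformly in $|\vt|\le\pi$,
$$
D_m(y^\Lambda-\phi)=\mathfrak d(H_+)\,\mathfrak d(H_-)+O(e^nm^{-1/2}).
$$

Translation by $L$ is a M\"obius map of the disc, and it transforms Hankel operators into unitarily equivalent ones. It takes $z^m$ to $\exp(2i\eps m\arctan(e^{-x}/m))$. On the arc $x\ge-n$ this equals $\exp(2i\eps e^{-x})$ up to $O(e^{Cn}m^{-2})$ in the $C^1$-norm. The same applies at the other end. Now use $\|H(u)\|_2\le C\|u\|_{H^1(\T)}$, where $H^1$ is the Sobolev space. Let $\mathbf y$ be the restriction of the pair $(y(L+\cdot),y(-L-\cdot))$ to $[-n,\Lambda+R]$. It follows that
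$$
\mathfrak d(H_+)\,\mathfrak d(H_-)=\Psi(\mathbf y)+O\big(e^{C(n+\Lambda)}m^{-2}(1+\|\mathbf y\|_{H^1})\big),
$$
where $\Psi$ does not depend on $m$ and
$$
|\Psi(\mathbf y)-\Psi(\mathbf y')|\le e^{C(n+\Lambda)}(1+\|\mathbf y\|_{H^1})\|\mathbf y-\mathbf y'\|_{H^1}.
$$

By Proposition \ref{p.G}(i)--(ii), the mean of $\mathbf y$ under $\EE'$ converges in $H^1$, and its covariance converges in the trace norm on $H^1$. The errors are $O(e^{C(n+\Lambda)}r(L))$. By the Powers--St{\o}rmer inequality $\|\cC^{1/2}-\tilde\cC^{1/2}\|_2^2\le\|\cC-\tilde\cC\|_1$, we can couple $\mathbf y$ to its limit with a mean square distance of this order. Hence $\EE'\Psi(\mathbf y)$ converges with an error $O(e^{C(n+\Lambda)}r(L)^{1/2})$.

Take $\Lambda$ to be a large multiple of $n$, and use (i), (\ref{f.ZL}), (\ref{f.trunc}) and Proposition \ref{p.G}(iii). We obtain numbers $a_n$, independent of $m$, such that
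$$
\bar Z_{m,L}/G(L)=a_n+O(e^{-n})+O\big(e^{Cn}r(L)^{1/2}\big),\qquad1\le n\le cL.
$$
Apply this to $m$ and to any $m'>m$, with the same $n\approx c'\log(1/r(L))$ for a small $c'$. This proves (iii).
\end{proof}

\begin{theorem}\label{t.Z}
There is an analytic function $a$ on $\cD$, positive at all real points, with the following property. For real $t$, and locally uniformly in $h$ with $|\Im h_1|<\pi/2$,
$$
Z_m(t,h)=G(L)\big(a(t,h)+O(r(L)^\delta)\big),\qquad m\to\iy,
$$
where $\delta>0$ may depend on the compact set.
\end{theorem}
\begin{proof}
By Lemma \ref{l.rough}, the analytic functions $(\bar Z_{m,n}-\bar Z_{m,n'})/G(L)$ are bounded by $e^{Cn}$ on compact subsets of $\cD$. On a real box they are $O(e^{-Nn})$ for every $N$. By the two constants theorem they are $O(e^{-Nn})$ for every $N$ on compact subsets of $\cD$.

Summing over $n$, we see that $\bar Z_{m,L}/G(L)$ is locally bounded, uniformly in $m$. A second application of the two constants theorem extends Proposition \ref{p.real}(iii) to $\cD$. Denote the limit by $a$. At a real point Lemma \ref{l.rough} gives $a\ge e^{-Cn}-C_Ne^{-Nn}$ for all $n$ and $N$. Hence $a>0$ there.

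It remains to remove the mean over $\vt$. By the two constants theorem in the variables $(t,h,\vt/L)$, Proposition \ref{p.real}(ii) holds on compact subsets of $\cD$ for complex $|\vt|\le2L$. Integrate $Z_{m,L}(\vt)/(1-e^{-i\vt})$ around the rectangle $|\Re\vt|\le\pi$, $|\Im\vt|\le L$. The result is $2\pi Z_m$. The vertical sides cancel up to $O(m^{-N})$. On the horizontal sides we expand the geometric series and move finitely many terms back to the real axis. This gives
$$
Z_m=\sum_{|k|\le k_0}\frac1{2\pi}\int_{-\pi}^\pi Z_{m,L}(\vt)e^{-ik\vt}\,d\vt+O(m^{C-k_0}),
$$
where $C$ does not depend on $k_0$.

Replacing $h_1$ by $h_1+i\pi k$ multiplies $e^{\langle h,X-\vt\sigma\rangle}$ by $(-1)^{km}e^{-ik\vt}$. Thus the $k$th term is $(-1)^{km}\bar Z_{m,L}$ evaluated at $h_1+i\pi k$. For $k\ne0$ and $|\Im h_1|<\pi/2$, this replacement strictly decreases $\Re\beta$. By Proposition \ref{p.G}(iv), these terms are smaller than $|G(L)|$ by a power of $m$. So is the remainder if $k_0$ is large.
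\end{proof}

We also need a bound which is uniform for large $h$.

\begin{lemma}\label{l.large}
If $\Re h_2=0$, then $|Z_m(t^0,h)|\le m^{C(1+(\Re h_1)^2)}$, with $C$ independent of $h$.
\end{lemma}
\begin{proof}
Lemma \ref{l.rough} gives $Z_m(pt^0,0)\le m^C$ for some $p>1$. By H\"older's inequality it suffices to show that $\E e^{u\sum\eps_j}\le m^{C(1+u^2)}$ for real $u$. The sum $\sum\eps_j$ differs from $\sum\eps_j\chi_L(x_j)$ by at most $\mathcal N$. For the latter sum we use (\ref{f.BO}) and $\int\chi_L\Gamma_1\chi_L=O(L)$. Proposition \ref{p.bound} gives $\E e^{u\mathcal N}\le Ce^{Cu^2}$.
\end{proof}


\section{Proof of the asymptotic formula}\label{s.proof}

We begin by transforming the multiple integral. For $\nu>0$ and $\eps\in\{\pm1\}^m$ put
$$
W_\eps(v)=\frac{\prod_jK(v_j)^m}{m!\,(2\zeta\sin\zeta)^m\,\Omega(0)\,\Omega(v)}
\prod_{j<k,\ \eps_j=\eps_k}\frac{s(v_{jk})^2}{s(v_{jk})^2+\sin^2\zeta}.
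$$
Consider the contours $\mathcal L_\tau=\{v:\Im v_j=-\tau\eps_j\}$, $0\le\tau\le\zeta/2$. On them $v_{jk}$ is real if $\eps_j=\eps_k$, and $|\Im v_{jk}|<\pi$ otherwise. Hence $W_\eps$ has no singularity there. Since $\sum_{j<k}|v_{jk}|\le(m-1)\sum|v_j|$, we have
\begin{equation}\label{f.W}
W_\eps(v)=O\big(e^{-\kappa_0\sum|v_j|}\big)\quad\mbox{on }\mathcal L_\tau
\end{equation}
for fixed $m$. For $|\Re h_2|<2(1-\nu)$ we can therefore define, independently of $\tau$,
$$
Y_m(h)=\sum_\eps\int_{\mathcal L_\tau}W_\eps(v)\exp\sum_j\Big(h_1\eps_j+\frac{h_2v_j}{2\nu}\Big)\,dv.
$$

\begin{proposition}\label{p.gas}
If $\nu>0$ and $|1+\Re\al|<\kappa_0$, then $P_\al(m)=Y_m(h(\al))$.
\end{proposition}
\begin{proof}
We have
$$
\frac1{s(\la+i\zeta/2)s(\la-i\zeta/2)}=\frac i{\sin\zeta}\sum_{\eps=\pm1}\frac{\eps\,e^{\la+i\eps\zeta/2}}{s(\la+i\eps\zeta/2)}.
$$
With $u_j=\la_j+i\eps_j\zeta/2$, multilinearity and Cauchy's determinant formula give
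$$
\mathcal I(\la)=\Big(\frac i{\sin\zeta}\Big)^m\sum_\eps\prod_j\frac{\eps_je^{u_j}}{s(u_j)^m}\prod_{j<k}s(u_{jk}).
$$
In each term we substitute $\la_j=v_j+i\eps_j\zeta/2$, so that $v\in\mathcal L_{\zeta/2}$. Then $\cosh(\la_j/\nu)=i\eps_jS(v_j)$, $S(\la_{jk})=\eps_j\eps_kS(v_{jk})$ and $s(\la_j+i\zeta/2)s(\la_j-i\zeta/2)=s(u_j)s(v_j)$. If $\eps_j\ne\eps_k$, then also $s(\la_{jk}+i\zeta)s(\la_{jk}-i\zeta)=s(u_{jk})s(v_{jk})$. The signs and the powers of $i$ cancel, and the term becomes $W_\eps(v)e^{\sum(u_j+\al\la_j)}$.
\end{proof}

\begin{proposition}\label{p.cue}
For $\nu>0$ we have $Y_m(h)=\sC^{-m^2}Z_m(t^0,h)$, and for $\nu=0$ we have $P(m)=\sC^{-m^2}Z_m(t^0,0)$. Moreover,
\begin{equation}\label{f.C}
\log\sC=\frac1{2\pi}\int_\R\log\frac{\nu\sinh2x}{\sinh2\nu x}\,\frac{dx}{\cosh x}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\nu>0$. We take $\tau=0$, substitute $v=2\nu x$ and divide by the density (\ref{f.cue}). This gives
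$$
Y_m(h)=\E\exp\Big(\frac12\sum_{j,k=1}^m\big(\eps_j\eps_kU_1(x_{jk})+U_2(x_{jk})\big)-m\sum_jV(x_j)+\langle h,X\rangle\Big)
$$
with the smooth even functions
$$
U_1=\log\Big|\frac{\coth(x/2)\sinh2\nu x}{\sinh(2\nu x+i\zeta)}\Big|,\quad
U_2=\log\frac{\nu\cosh x}{|\sinh(2\nu x+i\zeta)|},\quad
V=\log\frac{2\nu\sinh x}{\sinh2\nu x}.
$$
The diagonal terms account for the constant factor $(2\nu/\sin\zeta)^m$.

For $d>0$ and $0\le\theta\le\pi$, the Fourier transform of the second derivative of $x\mapsto\log|\sinh(d\,x+i\theta)|$ is
$$
\pi\omega\,\frac{\cosh((\pi-2\theta)\omega/2d)}{\sinh(\pi\omega/2d)}.
$$
It follows that $U_1$ and $-U_2''$ have the Fourier transforms $T_1/\Gamma_1$ and $t_2^0T_2/\Gamma_2$. The density $\varrho=1/(\pi\cosh x)$ has the Fourier transform $1/\cosh(\pi\omega/2)$, and the same formula shows that $(U_2*\varrho)''=V''$. Comparing the behaviour at infinity, we get $U_2*\varrho=V-\log2$. After centring, the exponent therefore equals
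$$
\tfrac12(X,t^0TX)+\langle h,X\rangle-\frac{m^2}2\Big(\int V\varrho+\log2\Big).
$$
Since $\int\varrho\log\cosh x\,dx=\log2$, the last term is $-m^2$ times the right hand side of (\ref{f.C}).

For fixed $m$ we may let $\nu\to0$ in $P(m)=Y_m(h(0))$ and in the resulting identity between the integrands. Dominated convergence applies because $ce^{(2-\epsilon)|x|}\le\nu\sinh2x/\sinh2\nu x\le Ce^{2|x|}$ uniformly for small $\nu$. This gives the case $\nu=0$.

Finally we check that (\ref{f.C}) agrees with (\ref{f.const}). For $\nu=0$ this follows from $\int\varrho\log|\sinh x|\,dx=0$ and Malmsten's integral $\int\varrho\log|x|\,dx=2\log(\sqrt{2\pi}\,\Gamma(3/4)/\Gamma(1/4))$. The difference between the cases $\nu$ and $0$ is found by integrating
$$
\log\frac{\sinh2\nu x}{2\nu x}=2\int_0^\iy\frac{1-\cos2\nu xt}{t(e^{\pi t}-1)}\,dt
$$
against $\varrho$.
\end{proof}

The next proposition supplies the positivity. By Proposition \ref{p.Lit},
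$$
d\mathbb P_m(p)=c_m\Omega(0)\iv\Phi_m(0,p)\,d\varpi_m(p)
$$
is a probability measure.

\begin{proposition}\label{p.spec}
Let $\nu>0$. For $h_1\in\C$, $u\in\R$ and $|\Re\al|<1/\nu$,
\begin{align}
Y_m(h_1,iu)&=\int\prod_{j=1}^m2\cosh(p_j-h_1)\,\hat K\Big(p_j+\frac{\pi u}4\Big)\,d\mathbb P_m(p),\label{f.spec1}\\
P_\al(m)&=\int\prod_{j=1}^m\frac1{2\cosh(p_j-i\al\zeta/2)}\,d\mathbb P_m(p).\label{f.spec2}
\end{align}
Consequently $Y_m(i\theta,0)$ is positive and decreasing for $0\le\theta<\pi/2$, and
\begin{equation}\label{f.mono}
0<P_{iu}(m)\le P(m),\qquad u\in\R.
\end{equation}
\end{proposition}
\begin{proof}
In the definition of $Y_m$ take $\tau=\zeta/2$, so that $\la=v+i\zeta\eps/2$ is real. Insert the factor
$$
1=c_m\,\Omega(\la)\iv\int\Phi_m(\la,p)\,d\varpi_m(p).
$$
By Lemma \ref{l.Phi}, $|\Phi_m(\la,p)|/\Omega(\la)\le C_\epsilon\Phi_m(0,p)e^{\epsilon\sum|\la_{jk}|}$. In view of (\ref{f.W}) we may interchange the integrations. Now
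$$
\frac{W_\eps(v)}{\Omega(v+i\zeta\eps/2)}=\frac{M(v)\prod_jK(v_j)^m}{m!\,(2\zeta\sin\zeta)^m\,\Omega(0)}
\prod_{\eps_j>\eps_k}\frac{s(i\zeta-v_{jk})}{s(v_{jk})},
$$
where $M$ is continued analytically. A pair with $\eps_j>\eps_k$ contributes the factor $-S(v_{jk})^2/(s(v_{jk})s(v_{jk}+i\zeta))$, which is regular for $-\zeta\le\Im v_{jk}\le0$. For fixed $p$, Lemma \ref{l.Phi} thus allows us to move the contour to $\tau=0$. We sum over $\eps$ by (\ref{f.R3}) and integrate by (\ref{f.R2}). This proves (\ref{f.spec1}).

We have $\hat K(p)\iv=4\cosh(p+i\zeta/2)\cosh(p-i\zeta/2)$. Hence (\ref{f.spec1}) and Proposition \ref{p.gas} give (\ref{f.spec2}) for $\Re\al=-1$, and both sides are analytic for $|\Re\al|<1/\nu$.

For the last assertions we combine the entries $\pm p_j$. In $Y_m(i\theta,0)$ they give $(2\cosh2p_j+2\cos2\theta)\hat K(p_j)^2$, and in $P_{iu}(m)$ they give $(2\cosh2p_j+2\cosh\zeta u)\iv$. An entry $0$ gives $2\hat K(0)\cos\theta$ and $(2\cosh(\zeta u/2))\iv$, respectively.
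\end{proof}

For example, if $\Delta=0$ and $m=2$, then $\mathbb P_2$ has a density proportional to $p/\sinh2p$, and (\ref{f.spec2}) gives the known value $P(2)=1/4-1/\pi^2$.

\begin{theorem}\label{t.main}
For every $-1<\Delta\le1$ there is a constant $A>0$ such that
$$
P(m)=A\,m^{-\gamma}\,\sC^{-m^2}(1+o(1)),\qquad m\to\iy,
$$
with $\gamma$ and $\sC$ given by (\ref{f.const}). If $\Delta<1$, the error is $O(m^{-\delta})$ for some $\delta>0$.
\end{theorem}
\begin{proof}
We first compute the exponent. We have $\Gamma(0)=(2/\pi^2,1/2)$. The functions (\ref{f.1-T}) take the values $1-\nu$ and $2(1-\nu)$ at $\omega=0$, and their product is
$$
(1+e^{-\pi|\omega|})\Big(\frac{1-e^{-\pi(1-\nu)|\omega|/2\nu}}{1-e^{-\pi|\omega|/2\nu}}\Big)^2.
$$
Using $\int_0^\iy\log(1+e^{-x})\,dx=\pi^2/12$ and $\int_0^\iy\log(1-e^{-x})\,dx=-\pi^2/6$, we find
$$
\beta(t^0,h)=\frac{2h_1^2}{\pi^2(1-\nu)}+\frac{h_2^2}{4(1-\nu)}-\frac1{12}+\frac{2\nu^2}{3(1-\nu)}.
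$$
In particular,
$$
\beta_\al:=\beta(t^0,h(\al))=-\gamma+\frac{\nu^2\al^2}{2(1-\nu)}.
$$
For $\nu=0$ the assertion now follows from Proposition \ref{p.cue}, Theorem \ref{t.Z} and Proposition \ref{p.G}(iv).

Let $\nu>0$. The same three results give
\begin{equation}\label{f.Yas}
\sC^{m^2}Y_m(h)=m^{\beta(t^0,h)}\big(\tilde a(h)+O(m^{-\delta})\big)
\end{equation}
locally uniformly for $|\Im h_1|<\pi/2$ and $|\Re h_2|$ small. The function $\tilde a$ is analytic and $\tilde a(0)>0$.

We claim that $\tilde a$ does not vanish at $h(-1)=(i\zeta/2,0)$. The zeros of $\theta\mapsto\tilde a(i\theta,0)$ are isolated, so there are $\theta>\zeta/2$, arbitrarily close to $\zeta/2$, with $\tilde a(i\theta,0)\ne0$. By Proposition \ref{p.spec}, $Y_m(h(-1))\ge Y_m(i\theta,0)>0$. Hence $\sC^{m^2}Y_m(h(-1))\ge m^{\beta_{-1}-o(1)}$. Because of the error term in (\ref{f.Yas}), this proves the claim.

Now consider the even analytic functions
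$$
A_m(\al)=\sC^{m^2}m^{-\beta_\al}P_\al(m)
$$
on the strip $|\Re\al|\le1$. For fixed $m$ we have $\log|A_m(\al)|\le C_m(1+|\al|^2)$. Let $m\le m'\le2m$. By Propositions \ref{p.gas} and \ref{p.cue}, formula (\ref{f.Yas}), Lemma \ref{l.large} and evenness, the following bounds hold at the boundary points $\al=\pm1+iu$, for every $u_0\ge1$:
$$
\log|A_m-A_{m'}|\le
\begin{cases}
C-\delta\log m&\mbox{if }|u|\le1,\\
C(u_0)&\mbox{if }|u|\le u_0,\\
C(1+u^2)\log m&\mbox{for all }u.
\end{cases}
$$
Inside the strip, $\log|A_m-A_{m'}|$ is at most the Poisson integral of these bounds. The Poisson kernel decays like $e^{-\pi|u|/2}$. If $u_0$ is large, the contribution of $|u|>u_0$ to the coefficient of $\log m$ is therefore less than half of the gain from $|u|\le1$.

Thus $A_m-A_{m'}=O(m^{-\delta'})$ on every compact subset of the open strip, with some $\delta'>0$. Summing over dyadic values of $m$, we obtain
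$$
A_m(\al)=A(\al)+O(m^{-\delta'})
$$
with an analytic function $A(\al)$. Near $\al=-1$ it coincides with $\tilde a(h(\al))$, so it is not identically zero.

It remains to show that $A=A(0)$ is positive. By (\ref{f.mono}),
$$
A_m(0)\ge m^{-\nu^2u^2/(2-2\nu)}\,|A_m(iu)|,\qquad u\in\R.
$$
Choose $u$ such that $A(iu)\ne0$ and $\nu^2u^2/(2-2\nu)<\delta'$. If $A(0)$ were zero, the left hand side would be $O(m^{-\delta'})$, which is impossible. Since $A_m(0)>0$, we conclude that $A>0$.
\end{proof}


\end{document}
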